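\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conj*}{Conjecture}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mrm}{\mathrm}
\newcommand{\mf}{\mathfrak}

\title[Critical values of spinor $L$-functions]{Modular symbols and Deligne's conjecture for spinor $L$-functions of $\mrm{GSp}(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Deligne's conjecture, with its exact rationality and Galois equivariance, for rank four motives in the cohomology of Siegel threefolds. We assume a non-vanishing condition at the central point, trivial central character, and a lower bound on the weight. The proof combines modular symbols attached to the Siegel Levi subgroup with two theta lifts to the metaplectic group.
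\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a pure motive over $\Q$ of odd weight and rank $2d$, with coefficients in a number field $E$. Complex conjugation splits its Betti realization into two halves $M_B^\pm$. Over $\C$, each half maps isomorphically onto the quotient of the de Rham realization by the middle step of the Hodge filtration. The determinants of these two maps in rational bases are the periods $c^\pm(M)\in(\C\otimes E)^\times$, well defined up to $E^\times$. Write $\mf g(\chi)$ for the Gauss sum of a Dirichlet character $\chi$.

\begin{conj*} (Deligne \cite{De79}) If $n$ is critical for $M$ and $\pm=(-1)^n\chi(-1)$, then
\begin{equation}\label{deligne}
\frac{L(n,M\otimes\chi)}{(2\pi i)^{dn}\,\mf g(\chi)^d\,c^\pm(M)}\in E(\chi).
\end{equation}
That is, this quotient is algebraic at each complex embedding of $E(\chi)$, and its values are permuted by $\mrm{Aut}(\C)$ as the embeddings are.
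\end{conj*}

For elliptic modular forms this is a theorem of Manin and Shimura, and it rests on the fact that a critical value is an integral over a path. We consider Siegel modular forms of degree two, where $c^\pm$ is a determinant of four integrals over $3$-cycles.

Let $\Pi$ be a globally generic cuspidal automorphic representation of $\mrm{GSp}(4,\A)$ with trivial central character and cuspidal transfer to $\mrm{GL}(4)$. Assume that $\Pi_\infty$ lies in the $L$-packet of the holomorphic discrete series of weight $(k_1,k_2)$, with $k_1\geq k_2\geq3$. Let $E$ be the field of rationality of $\Pi_f$. Then $\Pi_f$ cuts out a motive $M$ of rank four, in the sense of realizations, in the third cohomology of a Siegel threefold. We normalize it to have weight $3$, so that $L(s,M)=L(s-\frac32,\Pi)$ is the spinor $L$-function without its gamma factors. The critical integers are those with $|n-2|\leq(k_1-k_2)/2$.

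The critical values have been expressed in terms of several automorphic periods. Harris \cite{H04} uses his occult periods, defined by Bessel coefficients of coherent cohomology classes. Loeffler, Pilloni, Skinner and Zerbes \cite{LPSZ21} use Whittaker coefficients of these classes. Ash--Ginzburg \cite{AG94}, Grobner--Raghuram \cite{GR14} and Jiang--Sun--Tian \cite{JST19} use Shalika models on $\mrm{GL}(4)$. None of these periods is defined by the Betti cohomology of the threefold, and those works do not identify them with $c^\pm(M)$.

Let $S$ be the set formed by $2$ and the primes where $\Pi$ ramifies.

\begin{thm}\label{main}
Assume that $k_2\geq5$. Assume that there is an imaginary quadratic field, with character $\eta$, in which the primes of $S$ split and such that
$$
L(\tfrac12,\Pi)\,L(\tfrac12,\Pi\otimes\eta)\neq0.
$$
Then \eqref{deligne} holds for $M$, for every critical $n$ and every Dirichlet character $\chi$.
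\end{thm}

We make two comments. First, the conclusion involves no undetermined algebraic factor. Formulas for squares of periods cannot give this, since they lose a square root, and the proof goes through an identity that is linear in $c^+(M)$. Second, we do not treat $k_2\in\{3,4\}$ or representations for which the non-vanishing hypothesis fails. That hypothesis can often be read from one Fourier coefficient.

\begin{cor}\label{levelone}
Let $F$ be a cuspidal Hecke eigenform of even scalar weight on $\mrm{Sp}(4,\Z)$ that is not a Saito--Kurokawa lift. If its Fourier coefficient at $x^2+xy+2y^2$ is non-zero, then Deligne's conjecture holds for the motive of $F$ and all its Dirichlet twists.
\end{cor}

Indeed $2$ splits in $\Q(\sqrt{-7})$, which has class number one, so the hypothesis follows from the formula of Furusawa and Morimoto \cite{FM24}. Such forms exist in every sufficiently large even weight by \cite{KST12}.

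The paper is organized as follows. In section \ref{motives} we construct homology classes of both signs whose periods are Dirichlet series of Koecher--Maass type. In section \ref{zeta} we compute some terms of these series. In section \ref{theta} we show that changing the sign exchanges the series of the holomorphic form with that of the generic form. The model for this step is the factorization of genus periods on $\mrm{PGL}(2)$ into coefficients of half-integral weight \cite{Ko85}, \cite{Wa91}, \cite{DIT16}; the link between Bessel periods and metaplectic groups in higher rank is due to Furusawa \cite{Fu95}. Together with Poincar\'e duality, the exchange gives a rational bilinear form on one half of the homology. In section \ref{proof} we show that this form is not symmetric, and its alternating part gives the theorem.

\section{Motives for $\mrm{GSp}(4)$}\label{motives}

From now on the hypotheses of Thm. \ref{main} are in force. Let $D<0$ be the discriminant of $\eta$. It is odd and squarefree, and we fix $\delta\in\prod_{p\in S}\Z_p^\times$ with $\delta^2=D$. Put
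$$
b=\frac{k_1-k_2}2,\qquad l=\frac{k_1+k_2}2-1,\qquad j=k_2-3\geq2,\qquad\kappa=l+1+j,
$$
and $\chi_+=1$, $\chi_-=\eta$, $L^\pm=L^S(\frac12,\Pi\otimes\chi_\pm)$.

\subsection{Cohomology of Siegel threefolds}
Let $V$ be the quadratic space over $\Q$ with orthogonal basis $e_1,e_2,e_3,f_1,f_2$, where $(e_i,e_i)=1$ and $(f_i,f_i)=-1$. We identify $\mrm{PGSp}(4)$ with $G=\mrm{SO}(V)$. The multiplier becomes the spinor norm, through which quadratic Hecke characters are viewed as characters of $G(\A)$. Put
$$
e=e_3+f_2,\quad e'=\tfrac12(e_3-f_2),\quad \eps=e_2+f_1,\quad \eps'=\tfrac12(e_2-f_1).
$$
Let $V_0=\langle e_1,e_2,f_1\rangle$ and $G_0=\mrm{SO}(V_0)$. Let $a(t)$ multiply $e,e'$ by $t,t^{-1}$, and let $c(y)$ multiply $\eps,\eps'$ by $y,y^{-1}$. Their spinor norms are $t$ and $y$. The torus $T=\{c(y)\}$ is the stabilizer of $e_1$ in $G_0$. Write $x\wedge y$ for the map $z\mapsto(y,z)x-(x,z)y$. The elements $n(w)=\exp(w\wedge e)$, $w\in V_0$, form the unipotent radical $N$ of the Siegel parabolic subgroup. We put $K_\infty=\mrm{SO}(3)\times\mrm{SO}(2)$, write $\mf k\oplus\mf p$ for the complexified Cartan decomposition, and denote identity components of real groups by a superscript $+$.

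Let $\psi$ be the character of $\Q\backslash\A$ equal to $e^{2\pi ix}$ on $\R$. For a cusp form $F$ and $u\in V_0$ put
$$
F_u(g)=\int_{V_0\backslash V_0(\A)}F(n(w)g)\psi(-(u,w))\,dw.
$$
For $t\in\Q^\times$ we have $F_{tu}(g)=F_u(a(t)g)$.

Write $\Pi^2=\Pi$, and let $\Pi^1$ have the same finite part and the holomorphic discrete series at infinity. Both are cuspidal with multiplicity one \cite{GT19} and tempered \cite{Ca12}. The field $E$ is totally real. The representation $\Pi_f$ has a model over $E$, with an invariant symmetric form, and we use the same letter for it. All numbers below depend on an embedding of $E$. We regard them as elements of $\C\otimes E$, and inequalities are meant at every embedding.

Let $X$ be the Shimura variety of $G$ and $V_\lambda$ the representation of highest weight $(l-2,b)$. Then
$$
M_B=\mrm{Hom}_{G(\A_f)}\big(\Pi_f,H^3_c(X,V_\lambda)\otimes E\big),
$$
and $M_{dR}$ is defined in the same way. As $\Pi$ is not CAP, the support condition is irrelevant. The Hodge types are $(l+1,2-l)$, $(b+2,1-b)$ and their conjugates, each with multiplicity one. See \cite{We05}, \cite{We09}, \cite{H04} for these facts. The involution $F_\infty$ is right translation by $c(-1)\in G(\R)$.

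Let $\omega_1$ generate $F^{l+1}M_{dR}$. Complete it to a basis of $F^2M_{dR}$, and let $\omega_2$ be the component of type $(b+2,1-b)$ of the second vector. The class $\omega_i$ comes from one of the two summands $\pi_i$ of $\Pi^i_\infty|_{G(\R)^+}$. The minimal $K_\infty$-types $\tau_1,\tau_2$ of $\pi_1,\pi_2$ have Blattner parameters $(k_1,k_2)$ and $(k_1,2-k_2)$. We choose the base point so that, for $F\in\pi_1\otimes\Pi_f$ and $h\in G_0(\A)$,
\begin{equation}\label{cone}
F_u(h)\neq0\ \Longrightarrow\ (u,u)<0\ \text{ and }\ (h_\infty^{-1}u,\eps)>0.
\end{equation}
The base point and the $\tau_i$ are defined over $\Q(i)$. Fix projections $\bigwedge^3\mf p\otimes V_\lambda^\vee\to\tau_i$ over $\Q(i)$. The harmonic form $\omega_i(v)$, for $v\in\Pi_f$, is then given by cusp forms $F^i_{v,q}\in\Pi^i$ depending linearly on $q\in\tau_i$.

\begin{defn}
We write $z\approx z'$ if $z/z'\in\Q(i)^\times E^\times\subset(\C\otimes E)^\times$. For $\sigma\in\mrm{Aut}(\C)$, define $t_\sigma\in\widehat\Z^\times$ by $\sigma\psi(x)=\psi(t_\sigma x)$ on $\A_f$. A $\C\otimes E$-linear form $\ell$ on $\C\otimes\Pi_f$ or $\C\otimes\Pi_S$ is arithmetic if $\sigma(\ell(v))=\ell(a(t_\sigma)\sigma v)$ for all $\sigma$ and $v$.
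\end{defn}

If two non-zero arithmetic forms are proportional, their ratio lies in $E^\times$.

\subsection{The Deligne periods}
Poincar\'e duality gives an alternating form $\langle\,,\rangle$ on $M_B$, and $(2\pi i)^{-3}\langle\,,\rangle$ is rational on $M_{dR}$. Put $Q_i=\langle\omega_i,F_\infty\omega_i\rangle$. Let $\cH_\pm$ be the space of linear forms $\langle m,\cdot\rangle$ with $m\in M_B^\pm$. Since $F_\infty$ reverses the orientation of $X$, these are the forms $x$ on $M_B$ with $x\circ F_\infty=\mp x$.

\begin{lem}\label{duality}
(i) If $x_1,x_2$ is a basis of $\cH_\pm$, then $c^\pm(M)=(2\pi i)^{-6}\det(x_r(\omega_s))$.

(ii) The numbers $x(\omega_i)$ are purely imaginary for $x\in\cH_+$ and real for $x\in\cH_-$.

(iii) For $x\in\cH_+$ and $y\in\cH_-$ we have $\sum_{i=1}^2x(\omega_i)y(\omega_i)/Q_i\in E$.

(iv) We have $(-1)^{k_2}Q_1/Q_2>0$.
\end{lem}

\begin{proof}
The dual of $M_{dR}/F^2$ is $F^2$, which gives (i). De Rham rationality gives $F_\infty\omega_i=\overline\omega_i$, whence (ii). Up to a factor $\pm2$, the sum in (iii) is the dual of $\langle\,,\rangle$ written in the basis $\omega_i,F_\infty\omega_i$. For (iv), the differences of the Hodge indices of $\omega_1$ and $\omega_2$ are $2l-1$ and $2b+1$. The Hodge--Riemann relations therefore give the sign $(-1)^{l-b-1}=(-1)^{k_2}$.
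\end{proof}

The following result is obtained from the transfer of $\Pi$ to $\mrm{GL}(4)$.

\begin{pro}\label{shalika} \cite{GR14}, \cite{JST19}.
There exist $\Omega^\pm\in(\C\otimes E)^\times$ such that \eqref{deligne} holds for all critical $n$ and all $\chi$, with $\Omega^\pm$ in place of $c^\pm(M)$.
\end{pro}

Euler factors at critical points lie in $E^\times$. Hence $L^\pm$ is non-zero at every embedding of $E$, and Thm. \ref{main} reduces to the two assertions $L^\pm\in(2\pi i)^4c^\pm(M)E^\times$.

\subsection{The cycle classes}
On $G_0(\A)$ we use the hyperbolic area on $G_0(\R)/\mrm{SO}(2)$, mass one on $\mrm{SO}(2)$, and rational volumes for compact open subgroups of $G_0(\A_f)$. For a cusp form $F$ put
$$
\cK^\pm(F)=\int_0^\infty\!\!\int_{G_0(\Q)\backslash G_0(\A)}F(a(t)h)\chi_\pm(h)\,t^j\,dh\,d^\times t.
$$
For $n\in\Q$, let $\cK^\pm_n(F)$ be the same integral with $F$ replaced by $\sum_{(u,u)=n}F_u$.

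\begin{lem}\label{conv}
The integral of $\sum_u|F_u(a(t)h)|t^j$ converges, so $\cK^\pm=\sum_n\cK^\pm_n$. It grows at most polynomially when $F$ is translated by $G(\R)$.
\end{lem}

\begin{proof}
Let $h$ have height $y$ in a Siegel set; then $u$ runs through a fixed lattice. All derivatives of $F$ are $O(\min(1,t^{-A}))$ on $N(\A)a(t)h$, for every $A$. By Parseval's formula and a lattice point count,
$$
\sum_u|F_u(a(t)h)|^2(1+t\|h_\infty^{-1}u\|)^4\ll\min(1,t^{-A}),\qquad
\sum_u(1+t\|h_\infty^{-1}u\|)^{-4}\ll y(1+t^{-1})^3.
$$
Apply the Cauchy--Schwarz inequality. The measure in the cusp is $dy/y^2$, and $j>3/2$. The implied constants grow polynomially under translation.
\end{proof}

Let $\zeta$ be a Schwartz function on $V_0(\Q_p)$. Integrating $n(w)F$ against its Fourier transform multiplies $F_u(a(t)h)$ by $\zeta(h_p^{-1}u)$. We call this operation \emph{localization} at $p$. Take $p=2$, and let $\zeta$ be the characteristic function of the vectors $x$ in a large lattice with $(x,x)\in n+2^m\Z_2$. By Lem. \ref{conv}, the value of $\cK^\pm$ on the localized form tends to $\cK^\pm_n(F)$ as $m\to\infty$. Thus linear identities can be separated into their terms.

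Let $v^0$ be a rational spherical vector in $\Pi^S_f$. For $v\in\Pi_S$ put
$$
v_+=v\otimes v^0,\qquad v_-=v\otimes\Big(\prod_{p\mid D}n(-\eps/D)_p\Big)v^0.
$$
Let $q_i\in\tau_i$ be a non-zero $\Q(i)$-rational vector fixed by $\mrm{SO}(2)=K_\infty\cap G_0(\R)$.

\begin{pro}\label{cycles}
There are $E$-linear maps $x_\pm:\Pi_S\to\cH_\pm$ and constants $C_i\in\Q(i)^\times$, independent of the sign, such that
$$
x_\pm(v)(\omega_i)=C_i\,\cK^\pm(F^i_{v_\pm,q_i}).
$$
\end{pro}

\begin{proof}
Realize $V_\lambda^\vee$ by polynomials on pairs $(z,z')$ spanning an isotropic plane. The rational vector
$$
y_\lambda=(e',z)^j\big((e,z)(e',z')-(e,z')(e',z)\big)^b
$$
is fixed by $G_0$, and $a(t)$ multiplies it by $t^{-j}$. At a small level $K$, the map $(h,t)\mapsto a(t)h$ from $G_0(\Q)\backslash G_0(\A)/\mrm{SO}(2)(K\cap G_0(\A_f))\times\R_{>0}$ to $X$ is proper. With the coefficient $\chi_\pm y_\lambda$, it defines a rational Borel--Moore $3$-cycle \cite{AsB90}. Let $x_\pm(v)(m)$ be the integral of $m(v_\pm)$ over this cycle, multiplied by the volume of $K\cap G_0(\A_f)$. Translation by $c(-1)$ reverses the orientation of the cycle and multiplies $\chi_\pm$ by $\pm1$. So $x_\pm(v)\in\cH_\pm$.

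The integral can be computed with rapidly decreasing forms (loc. cit.). This gives the formula, where $C_iq_i$ is the projection to $\tau_i$ of a generator of $\bigwedge^3(\mf m\cap\mf p)\otimes y_\lambda$ and $\mf m=\mf{so}(V_0)\oplus\mf{so}(V_0^\perp)$. It remains to see that $C_i\neq0$.

Consider the two isotropic flags formed by $e_3+ie_1$ and $f_1+if_2$, taken in either order, and their conjugates. For one of them, with stabilizer $\mf b$, the type $\tau_i$ is generated by the product of $\bigwedge^3(\mf b\cap\mf p)$ and the highest weight line. An element of $\mf m\cap\mf b$ has trivial component in $\mf{so}(V_0^\perp)$, because that component preserves an anisotropic line. It then kills the isotropic plane, which projects isomorphically to $V_0^\perp$. So it kills $e_1$ and $f_1$, and is zero. Thus $\mf m\oplus\mf b$ is the whole Lie algebra. It follows that $\bigwedge^3(\mf m\cap\mf p)$ pairs non-trivially with $\bigwedge^3(\mf b\cap\mf p)$, and that the $\mf m$-eigenvector $y_\lambda$ pairs non-trivially with the highest weight line.
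\end{proof}

We write $P^\pm_{i,n}(v)=C_i\cK^\pm_n(F^i_{v_\pm,q_i})$, so that $x_\pm(v)(\omega_i)=\sum_nP^\pm_{i,n}(v)$.

\section{Zeta integrals}\label{zeta}

\subsection{Archimedean computation}
Realize $\tau_2$ by polynomials of degree $l$ on the isotropic cone of $\langle e_1,e_2,e_3\rangle\otimes\C$. We may take $q_2=(e_3,z)^l$. Put $q_2'=(e_1,z)^l$ and $z(\theta)=e_3+i\cos\theta\,e_1+i\sin\theta\,e_2$. For $h\in G_0(\R)^+$ write
$$
h^{-1}e_1=r(\cos\theta_0\,e_1+\sin\theta_0\,e_2)+sf_1,\qquad r=\sqrt{1+s^2}.
$$
The measure on $T(\R)^+\backslash G_0(\R)^+/\mrm{SO}(2)$ is $ds$.

\begin{pro}\label{bessel}
Up to a scalar, there is a unique continuous linear form on $\pi_2$ that is invariant under $T(\R)^+$ and transforms under $n(w)$ by $\psi((e_1,w))$. Its matrix coefficient at $q\in\tau_2$ is
\begin{equation}\label{explicit}
\cB_q(a(t)h)=t^{l+1}\int_\R e^{-2\pi tr\cosh\phi}\,(r\cosh\phi+s)^{-b-1}\,q(z(\theta_0+i\phi))\,d\phi.
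\end{equation}
\end{pro}

\begin{proof}
As $T(\R)$ meets both components of $G(\R)$, uniqueness is that of Bessel models \cite{JSZ10}. For existence we use a Penrose transform. For $z,z'$ spanning an isotropic plane put
$$
\Phi(z,z')=\exp\Big(2\pi i\frac{(e_1,z)}{(e,z)}\Big)(e,z)^{b-l}\big((e,z)(e_1,z')-(e,z')(e_1,z)\big)^{-b-1}.
$$
Take $z'=f_1+if_2$. Let $\varpi$ be the $\mrm{SO}(3)$-invariant one-form of degree one on the conic that equals $d\theta$ along $z(\theta)$. For $g\in G(\R)^+$, the form $\Phi(gz,gz')q(z)\varpi$ has degree zero and two essential singularities. Integrate it between them along the path $\theta=\theta_0+i\phi$ if $g=n(w)a(t)h$, and along the translate of this path by $K_\infty$ in general. The integrand decays rapidly at both ends and has no pole on the path. We get a smooth function of moderate growth and of type $\tau_2$. It has the required equivariance and is proportional to \eqref{explicit}.

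Let $\mf n_z$ be the nilradical of the stabilizer of the flag $\langle z\rangle\subset\langle z,z'\rangle$. The right derivative of $\Phi(gz,gz')$ along $\mf n_z$ vanishes. Write $\tau_2=H^0(\mathcal L)$ for a line bundle $\mathcal L$ on the conic. The derivative of our function, as a map on $\mf p\otimes\tau_2$, then factors through $H^0(\mathcal L\otimes\mf p/(\mf p\cap\mf n_z))$. This bundle is filtered by line bundles of weights $\Lambda+\alpha$, where $\Lambda$ is the Blattner parameter and $\alpha$ runs through the positive non-compact roots. So the types $\Lambda-\alpha$ are killed. These are Schmid's equations. Since $l\geq2$, their solutions define homomorphisms from $\pi_2$ \cite{Y90}. Moderate growth gives continuity, by the theorem of Casselman and Wallach.
\end{proof}

\begin{cor}\label{arch}
We have
$$
\int_0^\infty\!\!\int_\R\cB_{q_2}(a(t)h)\,t^j\,ds\,d^\times t\in\pi^{1-\kappa}\Q^\times,\qquad
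\int_0^\infty\cB_{q'_2}(a(t))\,t^{b-1}d^\times t\in\pi^{1-l-b}\Q(i)^\times.
$$
\end{cor}

\begin{proof}
The point $(x_0,x_1,x_2)=(r\cosh\phi,s,r\sinh\phi)$ runs through the hyperbolic plane, with area element $ds\,d\phi$. By Laplace's formula for the Legendre polynomial $\mrm P_b$, the first integral is
$$
\frac{\Gamma(\kappa)}{(2\pi)^\kappa}\int x_0^{-\kappa}(x_0+x_1)^{-b-1}ds\,d\phi
=\frac{\Gamma(\kappa)}{(2\pi)^{\kappa-1}}\int_1^\infty x^{-\kappa}\mrm P_b(x)\,dx.
$$
The last integral is positive and rational. The second integral of the statement equals $i^l\,\Gamma(l+b)(2\pi)^{-l-b}\int_\R(\cosh\phi)^{-2b-1}d\phi$, and the integral over $\phi$ lies in $\pi\Q^\times$.
\end{proof}

\begin{pro}\label{hol}
We have $P^+_{1,D}=C\,\pi^{l+2-\kappa}\sqrt{|D|}\;\ell_1$, with $C\in\Q(i)^\times$ and $\ell_1$ arithmetic.
\end{pro}

\begin{proof}
Rescale $q_1$ in $\Q(i)^\times$ if necessary. For $h\in G_0(\R)^+$, the classical Fourier expansion reads
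$$
(F^1_{v,q_1})_u(a(t)h)=(2\pi i)^{l+1}t^{l+1}e^{-2\pi t(u,hf_1)}A_u(v)(hf_1),
$$
where $A_u(v)$ is a harmonic polynomial of degree $b$ on $V_0$. The exponent of $2\pi i$ is $(k_1+k_2)/2$ because $V_\lambda$ has weight zero. The $q$-expansion principle says that the coefficients of $A_u$ are arithmetic.

Let $(u,u)=D$. The integral over the finite adeles is a finite sum with rational coefficients, and commutes with $a(t_\sigma)$. Averaging over the stabilizer of $u$ in $G_0(\R)$ replaces $A_u(v)(hf_1)$ by $\pm A_u(v)(u)|D|^{-b/2}\mrm P_b(x)$, where $x=(u,hf_1)/\sqrt{|D|}$. The archimedean integral is therefore the first one in Cor. \ref{arch} times $|D|^{-(\kappa+b)/2}$. Finally $\kappa+b=2l-1$ is odd.
\end{proof}

\subsection{The split Bessel period}
We define Whittaker functions using the stabilizer of the flag $\langle\eps\rangle\subset\langle\eps,e\rangle$. The character is $\psi(x)$ on each of the simple root elements $n(xe_1)$ and $\exp(x\,e'\wedge\eps)$. For $\chi$ quadratic and $F\in\Pi^2$ with Whittaker function $W$, Novodvorsky's identity \cite{No79} is
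\begin{equation}\label{novo}
\int_{\Q^\times\backslash\A^\times}F_{e_1}(c(y)g)\chi(y)\,d^\times y
=\int_{\A^\times}\!\int_\A W(c(y)n(z\eps')g)\chi(y)|y|^{-1}dz\,d^\times y.
\end{equation}
The right side is defined by continuation after inserting $|y|^s$. Its local factors $Z^\chi_p$ converge by temperedness and are non-zero linear forms. For unramified data they equal $L(\frac12,\Pi_p\otimes\chi_p)$.

The element of $K_\infty$ that changes the signs of $e_1$ and $e_3$ sends $\eps\wedge e$ to $2e'\wedge\eps$. By \eqref{cone}, our character therefore has, on the long simple root, the sign that occurs in holomorphic forms. For this sign the generic summand is the one with Blattner parameter $(k_1,2-k_2)$ \cite{Od94}, \cite{Mo04}. So the Whittaker functions $W_q$ of $\pi_2$ are supported on $G(\R)^+$, and
\begin{equation}\label{sgn}
Z_\infty^{\mrm{sgn}}=Z_\infty^1\quad\text{on }\pi_2.
\end{equation}
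We normalize $W_q$ so that this form has the matrix coefficient \eqref{explicit}. We normalize $W_v$, for $v\in\Pi_f$, by $W_v(1)=1$ on a rational paramodular newvector. The Whittaker function of $F^2_{v,q}$ is then $\Omega\,W_qW_v$ for some $\Omega\in(\C\otimes E)^\times$.

\begin{pro}\label{gen}
We have $P^+_{2,1}=C\,\pi^{1-\kappa}\,\Omega L^+\,\ell_2$, with $C\in\Q(i)^\times$ and $\ell_2$ arithmetic and non-zero.
\end{pro}

\begin{proof}
We argue as in \cite{Le20}, \S3.3. By uniqueness, $\sigma W_v(g)=W_{\sigma v}(c(t_\sigma^2)a(t_\sigma)g)$. After inserting $|y|^s$, the integral $Z^\chi_p$ is a rational function of $p^{-s}$ whose Laurent coefficients are finite sums. A change of variable in these sums shows that $Z^\chi_p$ is arithmetic.

Now unfold $P^+_{2,1}$ to an integral of \eqref{novo} over $T(\A)\backslash G_0(\A)\times\R_{>0}$. The archimedean factor is given by Cor. \ref{arch}. At $p\notin S$, the integral vectors of norm one form a single $G_0(\Z_p)$-orbit, so these primes contribute $L^+$. The remaining factor is $\ell_2(v)=\int_{T\backslash G_0(\Q_S)}Z^1_S(hv)\,dh$, a finite sum. If $Z^1_S(v)\neq0$, localizing $v$ close to $e_1$ makes it non-zero.
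\end{proof}

The next statement needs exact signs.

\begin{pro}\label{twist}
There are $\gamma\in\sqrt D\,\Q^\times$ and $R\in\Q_{>0}$ such that, for all $v\in\Pi_S$,
$$
P^-_{1,D}(v)=-\gamma\,P^+_{1,D}(v),\qquad
P^-_{2,D^2}(v)=(-1)^{k_2}\gamma R\,\frac{L^-}{L^+}\,P^+_{2,1}(a(D)v).
$$
\end{pro}

\begin{proof}
Let $p\mid D$. Define $\xi_p$ on $V_0(\Z_p)$ by $\xi_p(x)=\eta_p(k)$ if $x\equiv k\eps \bmod p$ with $k\in G_0(\Z_p)$, and $\xi_p(x)=0$ otherwise. Up to a scalar, it is the only function modulo $p$ that transforms by $\eta_p$, since every other vector is fixed by an element of non-trivial spinor norm. Hence
$$
\int_{G_0(\Z_p)}\psi_p(-(x,k\eps)/D)\,\eta_p(k)\,dk=\gamma_p\xi_p(x).
$$
Changing the signs of $e_1,e_2$ sends $\eps$ to $-2\eps'$. It follows that $\xi_p(x)=\eta_p(-2(x,\eps))$ when $x$ is isotropic modulo $p$ and $(x,\eps)$ is a unit. Taking $x=\eps$ above, we see that $\gamma_p$ is a non-zero rational multiple of a quadratic Gauss sum. So $\gamma=\prod\gamma_p\in\sqrt D\,\Q^\times$. In $\cK^-$ we may now replace $v_-$ by $v_+$, provided we multiply $F_u(a(t)h)$ by $\gamma\prod_{p\mid D}\xi_p(h_p^{-1}u)$.

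For the first formula, let $w$ be any place and $x\in V_0(\Q_w)$ have norm $D$. Put $\vartheta_w(x)=\eta_w(-2(x,\eps))$, understood as $1$ if $\eta_w=1$. Then $\vartheta_w(h^{-1}x)=\eta_w(h)\vartheta_w(x)$. Indeed, when $\eta_w\neq1$ the group $G_0(\Q_w)$ is the product of the stabilizers of $x$ and $\langle\eps\rangle$, and $\eta_w$ is trivial on the first. For rational $u$ of norm $D$, the product formula gives $\eta(h)=\prod_w\vartheta_w(h_w^{-1}u)$. On the support of $F_u$, the factor at $p\mid D$ is $\xi_p$ and the other finite factors are $1$. The real factor is $-1$ by \eqref{cone}. This proves the first formula.

For the second, put $d=|D|$, take $u=de_1$, and use \eqref{novo} with $F_{de_1}(g)=F_{e_1}(a(d)g)$. We compare the local factors with those of $P^+_{2,1}(a(d)v)$. They agree at $S$. At infinity they differ by a positive rational number, by \eqref{sgn}. The primes outside $S$ that do not divide $D$ give $L^-$.

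Let $p\mid D$. Only one $G_0(\Z_p)$-orbit contributes. It is represented by $h=\exp(d^{-1}e_1\wedge\eps)$, for which $h^{-1}u=de_1+\eps$ and $\xi_p(h^{-1}u)=\eta_p(h)=1$. Commuting $h$ with $n(z\eps')$ and rescaling $z$, we get a positive rational multiple of
$$
\int_{\Q_p^\times}\!\int_{\Q_p}\psi_p(-z)\,W(c(y)a(d)n(z\eps'))\,\eta_p(y)|y|^{-1}dz\,d^\times y,
$$
with $W$ spherical. Since $\eta_p$ is ramified, the part $|z|\leq1$ vanishes. For $|z|>1$, the Iwasawa decomposition gives
$$
W(c(y)a(d)n(z\eps'))=\psi_p\big(y/(dz)\big)\,W(c(y/z)a(dz)).
$$
This is zero unless $|y/z|\leq|dz|\leq1$, and the integral over $y$ then forces $|y|=|z|=p$. What remains is a positive rational multiple of
$$
\sum_{\alpha,\beta\in\mathbb F_p^\times}\psi_p(-\alpha/d)\,\psi_p\big(\beta/(d\alpha)\big)\,\eta_p(\beta/d)=p\,\eta_p(d).
$$
Moreover $\prod_{p\mid D}\eta_p(d)=1$. We have proved the second formula with $a(d)$ in place of $a(D)$ and without the sign.

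Finally, by left invariance under $a(-1)$, applying $a(-1)$ to $v$ has the same effect on $\cK^+_1$ as applying $c(-1)a(-1)\in K_\infty$ at infinity. This element multiplies $q_2$ by $(-1)^{l+b+1}=(-1)^{k_2}$.
\end{proof}

\subsection{Rationality of the Whittaker period}
The next argument is that of \cite{H04} and \cite{LPSZ21}. We go through it because we need the constant in the normalization \eqref{explicit}.

\begin{pro}\label{occult}
We have $\Omega L^+L^-\approx\pi^{l-1}Q_2$.
\end{pro}

\begin{proof}
Let $\chi$ be a non-trivial quadratic character with $\chi(-1)=(-1)^{b+1}$, taken to be $\eta$ if $b=0$. Then $L(b+\frac12,\Pi\otimes\chi)\neq0$, and this value is $\approx\pi^{2b}L^-$ by Prop. \ref{shalika}. Let $S'$ consist of $S$ and the primes where $\chi$ ramifies.

The stabilizer $H$ of $e_1$ in $G$ is $(\mrm{GL}(2)\times_{\det}\mrm{GL}(2))/\mathbb G_m$. Here $a(t)$ is $(\mrm{diag}(t,1),\mrm{diag}(t,1))$ and $c(y)$ is $(\mrm{diag}(y,1),\mrm{diag}(1,y))$. Let $\Phi_p$ be the characteristic function of $\Z_p^2$ for $p\notin S'$, and of $(0,1)+p^m\Z_p^2$ for $p\in S'$. Consider the section
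$$
(h_1,h_2)\longmapsto\chi(\det h_1)\prod_{i=1,2}|\det h_i|^s\int_{\A_f^\times}\Phi((0,t)h_i)\chi(t)|t|^{2s}d^\times t,
$$
multiplied by the archimedean section of weight $(b+1,b+1)$ with value $1$ at the identity. At $s=(b+1)/2$, its Eisenstein series $\mathcal E$ is $\chi\circ\det$ times a product of two holomorphic series $\sum\Phi'(m_1,m_2)(m_1z+m_2)^{-b-1}$, with $\Phi'$ rational valued. The $q$-expansions show that $(2\pi i)^{-b-1}\mf g(\chi)\mathcal E$ is a rational section of the line bundle of weight $(b+1,b+1)$ on the Shimura surface $Y$ of $H$.

The class $(2\pi i)^3F_\infty\omega_2/Q_2$ is a rational generator of $\mrm{gr}^{1-b}M_{dR}$. It gives rational cuspidal classes in $H^2$ of an automorphic bundle of rank $2l-1$ on $X$. Restrict these to $Y$, project to the line bundle that is Serre dual to that of $\mathcal E$, multiply by the section above, and apply the trace $(2\pi i)^{-2}\int_Y$. These operations are rational and are computed by harmonic forms \cite{H90}, \cite{H04}. The vector of $\tau_2$ that occurs is a $\Q(i)$-multiple of $q_2'$. The multiple is non-zero, because a product of two weight vectors for $\mrm{SO}(3)$ has non-zero Cartan component. Therefore, up to a constant in $\Q(i)^\times$, the form
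$$
v\longmapsto\frac{\mf g(\chi)}{\pi^bQ_2}\,I(v),\qquad I(v)=\int_{H(\Q)\backslash H(\A)}F^2_{v,q'_2}(h\,c(-1)_\infty)\,\mathcal E(h)\,dh,
$$
commutes with $\mrm{Aut}(\C)$. Measures are normalized as for $G_0$.

The integral $I(v)$ is that of Piatetski-Shapiro \cite{PS97}. It unfolds to the period \eqref{novo} with trivial character. The primes outside $S'$ give $L^{S'}(\frac12,\Pi)L^{S'}(b+\frac12,\Pi\otimes\chi)$, and the real place gives the second integral of Cor. \ref{arch}. At $S'$, choose $v$ with $Z^1_{S'}(v)\neq0$, localize it close to $e_1$, and then take $m$ large. For $v$ and its conjugates, the factor at $S'$ is a fixed rational multiple of
$$
\int_{\Z_{S'}^\times}Z^1_{S'}(a(t)v)\chi(t)\,d^\times t.
$$
This is non-zero, and its product with $\mf g(\chi)$ commutes with $\mrm{Aut}(\C)$. Hence $\pi^{-b}\pi^{1-l-b}\,\Omega L^+\cdot\pi^{2b}L^-\approx Q_2$.
\end{proof}

\section{Theta lifts}\label{theta}

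\subsection{The exchange of Hodge types}
Let $r_+$ and $r_-$ be the Weil representations of $\mrm{Mp}(4,\A)$ on $\mathcal S(V(\A)^2)$ attached to $\psi(x)$ and $\psi(x/D)$. Put
$$
\Theta_\pm(F,\varphi)(g)=\int_{G(\Q)\backslash G(\A)}\sum_{x\in V^2}(r_\pm(g)\varphi)(h^{-1}x)\,F(h)\chi_\pm(h)\,dh.
$$

\begin{lem}\label{same}
The spaces $\Theta_\pm(\Pi^i)$ are irreducible cuspidal representations, and
$$
\Theta_+(\Pi^1)=\Theta_-(\Pi^2),\qquad\Theta_+(\Pi^2)=\Theta_-(\Pi^1).
$$
\end{lem}

\begin{proof}
The lifts are cuspidal because $\Pi^i$ is tempered. They are non-zero because $L^\pm\neq0$, and each is then the product of the local lifts \cite{GQT14}. By multiplicity one for $\mrm{Mp}(4)$ \cite{GI21}, it suffices to compare local components.

At $S$, the character $\eta$ is trivial and $\varphi\mapsto\varphi(\delta^{-1}\,\cdot)$ intertwines $r_+$ with $r_-$. At $p\notin S$, the change of additive character twists the parameter by $\eta_p$, which cancels the twist by $\chi_-$, and the packet has one element \cite{GS12}. At infinity, write the Harish-Chandra parameter as $(\alpha;\beta)$ for $\mrm{SO}(3)\times\mrm{SO}(2)$. The lifts for the two signs of the additive character have parameters $(\alpha,-\beta)$ and $(\beta,-\alpha)$ \cite{AB98}. Exchanging $\alpha$ and $\beta$ exchanges $\Pi^1_\infty$ and $\Pi^2_\infty$, and both are invariant under twisting by the sign character.
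\end{proof}

\begin{pro}\label{exchange}
There are $\mu_1,\mu_2\in(\C\otimes E)^\times$ such that, for all $v\in\Pi_S$ and $n\in\Q$,
$$
P^-_{2,Dn}(a(\delta)^{-1}v)=\mu_1P^+_{1,n}(v),\qquad P^-_{1,Dn}(a(\delta)^{-1}v)=\mu_2P^+_{2,n}(v).
$$
\end{pro}

\begin{proof}
Fix an embedding of $E$. For a cusp form $f$ on $\mrm{Mp}(4,\A)$, take its Siegel Fourier coefficient at the hyperbolic plane. Evaluate it at $\mrm{diag}(t,t^{-1})$ in the real Siegel Levi subgroup and integrate against $t^jd^\times t$. Call the result $\Lambda(f)$. The pairs of vectors contributing to this coefficient of $\Theta_\pm$ form the $G(\Q)$-orbit of $y_+=(e,e')$, respectively $y_-=(e,De')$. The stabilizer is $G_0$, and the Levi element moves $y_\pm$ as $a(t)$ does. Hence
\begin{equation}\label{unfold}
\Lambda(\Theta_\pm(F,\varphi))=\int_{G_0(\A)\backslash G(\A)}\varphi(h^{-1}y_\pm)\,\chi_\pm(h)\,\cK^\pm(hF)\,dh.
\end{equation}
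Lem. \ref{conv} justifies the interchange of integrals.

Let $F$ have finite part $v_+$. We choose the finite parts of $\varphi_\pm$ as follows. At $S$, let $\varphi_+$ be the normalized characteristic function of a small neighbourhood of $y_+$, and let $\varphi_-=\varphi_+(\delta^{-1}\,\cdot)$. Note that $\delta^{-1}y_-=a(\delta)^{-1}y_+$. Outside $S$ take the characteristic function of $V(\Z_p)^2$, except for $\varphi_-$ at $p\mid D$. There, put $\varphi_-(x)=\eta_p(k)$ if $x\in V(\Z_p)^2$ and $x\equiv k(e,\eps)\bmod p$ with $k\in G(\Z_p)$, and put $\varphi_-(x)=0$ otherwise.

A pair in $V(\mathbb F_p)^2$ that does not span an isotropic plane is orthogonal to a non-degenerate plane. It is thus fixed by an element of non-trivial spinor norm. So $\varphi_-$ spans the space of functions on $V(\Z_p)^2$ modulo $p$ that transform by $\eta_p$. This line is stable under the perfect group $\mrm{Sp}(4,\Z_p)$, which therefore fixes $\varphi_-$. By Witt's theorem, the support of $\varphi_-$ meets the orbit of $y_-$ in one $G(\Z_p)$-orbit, that of $n(-\eps/D)^{-1}y_-=(e,De'+\eps)$.

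Up to non-zero constants independent of $v$, the finite part of \eqref{unfold} thus produces the vector $v_+$ for the sign $+$, and $(a(\delta)^{-1}v)_-$ for the sign $-$. By Prop. \ref{gen} and Prop. \ref{twist}, \eqref{unfold} is not identically zero on $\Pi^2$ for either sign. So, outside $S$, our data give non-zero spherical vectors of the local lifts. At $S$ they give the same vector for both signs.

Consider $\Theta_+(\Pi^1)=\Theta_-(\Pi^2)$. Any archimedean datum on one side is matched by a datum on the other so that the two lifts agree for all $v$. Apply $\Lambda$ and localize at $2$. The term $n$ on the first side then equals the term $Dn$ on the second. By \eqref{cone}, the terms with $n\geq0$ vanish on the first side. Hence they vanish on the second, for all archimedean data.

For $n<0$, each term is an integral of a Bessel period, and it factors by archimedean uniqueness \cite{JSZ10}. Vectors whose norms have the same sign are conjugate under $G_0(\R)a(\R_{>0})$. So on each side the archimedean linear form can be taken independent of $n$. It is non-zero on $q_i$, by the computations of Cor. \ref{arch} and Prop. \ref{hol}. Choose archimedean data for which the second side is not identically zero, and divide by the archimedean factors. This gives the first identity with $\mu_1\neq0$. The second follows in the same way from $\Theta_+(\Pi^2)=\Theta_-(\Pi^1)$.
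\end{proof}

\subsection{Petersson norms}
We also need a coarse relation. Write $z\asymp z'$ if $|z/z'|^m\in\pi^\Z E^\times$ for some $m\geq1$. This is implied by $z\approx z'$, and it ignores gamma values at half-integers and the usual changes of Haar measure.

\begin{pro}\label{norms}
We have $Q_1Q_2\asymp L^+L^-$.
\end{pro}

\begin{proof}
For rational $v\neq0$, the number $Q_i$ is $\asymp$ to the Petersson norm $\langle F^i_{v,q_i},F^i_{v,q_i}\rangle$.

Chen \cite{Ch22}, extending \cite{CI23}, proves that the Petersson norm of the normalized generic newform is $\asymp L(1,\Pi,\mrm{Ad})$. His archimedean Whittaker function is Moriyama's double Mellin--Barnes integral. Insert it in the archimedean factor of \eqref{novo} at $g=a(t)$ and take the Mellin transform in $t$. As in \cite{Mo04}, this is evaluated by gamma and beta integrals and Barnes' first lemma. At a suitable integer one obtains a product of powers of $2$, $\pi$, $i$ and gamma values at half-integers. The same holds for \eqref{explicit}, where the extreme vector $(e_2\pm ie_3,z)^l$ leads to Cauchy's beta integral. So the two normalizations differ by a factor $\asymp1$, and $Q_2\asymp\Omega^2L(1,\Pi,\mrm{Ad})$. By Prop. \ref{occult},
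\begin{equation}\label{ad}
L(1,\Pi,\mrm{Ad})\asymp(L^+L^-)^2/Q_2.
\end{equation}

By Prop. \ref{gen}, \ref{twist} and \ref{exchange}, we have $P^+_{1,D}\neq0$. So $\Pi^1$ has a non-zero Bessel period $B_u$ with $(u,u)=D$ and trivial character. Let $S'$ consist of $S$ and the divisors of $D$. By \cite{FM24}, Thm. 1.2,
$$
\frac{|B_u(F)|^2}{\langle F,F\rangle}=C\,\frac{L^{S'}(\frac12,\Pi)L^{S'}(\frac12,\Pi\otimes\eta)}{L^{S'}(1,\Pi,\mrm{Ad})}\;\alpha_\infty\prod_{p\in S'}\alpha_p.
$$
Here $C\asymp1$, and $\alpha_w$ is the regularized integral of the normalized matrix coefficient over the Bessel subgroup. Take $F_\infty$ to be the translate of $q_1$ fixed by the stabilizer of $u$. Siegel's gamma integral gives $\alpha_\infty\asymp e^{-4\pi\sqrt{|D|}}$, which cancels the exponential on the left.

The integral $\alpha_p$ can be restricted to the set where $|(u,w)|_p$ is bounded by a large constant, and it converges absolutely there \cite{Wa12}. Insert $x^{\mrm{len}(g)}$, where $\mrm{len}$ is the length in the Cartan decomposition. The resulting power series in $x$ is a rational function, by Casselman's asymptotics and Denef's theorem \cite{Den85}. Its coefficients are finite sums, and its value at $1$ is $\alpha_p$. Hence $\sigma\alpha_p(v)=\alpha_p(a(t_\sigma)v)$ for rational $v$. The squared absolute value of an arithmetic form obeys the same rule. The $q$-expansion principle now gives $1/Q_1\asymp L^+L^-/L(1,\Pi,\mrm{Ad})$, and we conclude by \eqref{ad}.
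\end{proof}

\section{Proof of the main result}\label{proof}

By Prop. \ref{shalika}, the following statement implies Thm. \ref{main}.

\begin{thm}
Under the hypotheses of Thm. \ref{main}, we have $L^\pm\in(2\pi i)^4c^\pm(M)E^\times$.
\end{thm}

\begin{proof}
Apply the first identity of Prop. \ref{exchange} with $n=D$, and the second with $n=1$. By Prop. \ref{twist} we obtain
\begin{align*}
\mu_1P^+_{1,D}(v)&=(-1)^{k_2}\gamma R\,(L^-/L^+)\,P^+_{2,1}(a(\delta)v),\\
\mu_2P^+_{2,1}(a(\delta)v)&=-\gamma\,P^+_{1,D}(v).
\end{align*}
These linear forms are non-zero, so
\begin{equation}\label{product}
\mu_1\mu_2=(-1)^{k_2}|\gamma|^2R\,L^-/L^+.
\end{equation}
The first line, together with Prop. \ref{hol}, \ref{gen} and \ref{occult}, gives
\begin{equation}\label{mu}
\mu_1\approx\pi^{-l-1}\Omega L^-\approx\frac{Q_2}{\pi^2L^+}.
\end{equation}

The forms $v\mapsto x_+(v)(\omega_1)$ and $v\mapsto x_+(v)(\omega_2)$ are linearly independent. This follows by localization, since $P^+_{1,D}\neq0$ and $P^+_{1,1}=0\neq P^+_{2,1}$. Hence $x_+$ is surjective. An element of $\cH_\pm$ is determined by its values on $\omega_1$ and $\omega_2$. Summing Prop. \ref{exchange} over $n$, we see that $x_+(v)\mapsto x_-(a(\delta)^{-1}v)$ is a well-defined $E$-linear isomorphism $J:\cH_+\to\cH_-$, and that
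\begin{equation}\label{J}
(Jx)(\omega_1)=\mu_2\,x(\omega_2),\qquad(Jx)(\omega_2)=\mu_1\,x(\omega_1).
\end{equation}
By Lem. \ref{duality} (iii), the bilinear form
$$
\beta(x,x')=\frac{\mu_2}{Q_1}\,x(\omega_1)x'(\omega_2)+\frac{\mu_1}{Q_2}\,x(\omega_2)x'(\omega_1)
$$
on $\cH_+$ takes values in $E$. Put $\rho=\mu_1Q_1/(\mu_2Q_2)$.

We claim that $\rho<0$. By Lem. \ref{duality} (ii) and \eqref{J}, we have $\mu_2^2<0$. By the theorem of Lapid and Rallis \cite{LR03}, we have $L^-/L^+>0$. So \eqref{product} and Lem. \ref{duality} (iv) show that $\mu_1\mu_2$ and $Q_1/Q_2$ both have the sign $(-1)^{k_2}$. The claim follows.

Next we show that $\rho\in E$. If $\beta$ also denotes its Gram matrix, the trace of $\beta^{-1}\,{}^t\beta$ is $\rho+\rho^{-1}$, which therefore lies in $E$. In particular $\rho$ is algebraic at each embedding. By \eqref{product}, \eqref{mu} and Prop. \ref{norms}, we have $\rho\asymp Q_1Q_2/(L^+L^-)\asymp1$. Since $\pi$ is transcendental, $\rho^m\in E$ for some $m\geq1$. Let $\iota$ be an embedding of $E$ and $\sigma\in\mrm{Aut}(\C)$. Then $\sigma(\rho_\iota)$ equals $\rho_{\sigma\iota}$ or its inverse. In the second case $\rho_{\sigma\iota}^{2m}=1$, so $\rho_{\sigma\iota}=-1$ is its own inverse. Thus $\rho\in E$.

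Let $x,x'$ be a basis of $\cH_+$. By Lem. \ref{duality} (i),
$$
\beta(x,x')-\beta(x',x)=(\rho^{-1}-1)\,\frac{\mu_1}{Q_2}\,(2\pi i)^6c^+(M).
$$
The left side lies in $E$, and $\rho^{-1}-1\in E^\times$. With \eqref{mu}, this gives $L^+\approx(2\pi i)^4c^+(M)$. Both sides are real, by Lem. \ref{duality} (ii), and $E$ is totally real. So the implied constant of $\Q(i)^\times$ lies in $\Q^\times$, which proves the assertion for the sign $+$.

Finally, compute $c^-(M)$ in the basis $Jx,Jx'$. By \eqref{J} it equals $-\mu_1\mu_2\,c^+(M)$, and the assertion for the sign $-$ follows from \eqref{product}.
\end{proof}

\end{document}
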